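\documentclass[10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hs}{\mathcal H}

\title{Area law from decay of correlations in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a line, exponential decay of correlations forces a pure quantum state to obey an entanglement area law. In the plane the known proofs break down, because a long boundary can hide much information from product observables, and Brand\~ao and Horodecki left open whether the implication survives. We prove it on the square lattice whenever the correlation length $\xi$ and the local dimension $d$ are such that $\xi\ln d$ lies below a positive threshold. For an arbitrary correlation length we prove that the area law follows from a bound on the mutual information at a single scale. In particular, it holds for clustering states which are locally close to a product state. No Hamiltonian, spectral gap or translation invariance is assumed, and the entropy bound holds for regions of any shape, with no logarithmic correction. The proof alternates a geometric estimate, which passes to a larger scale, with a dimension-free decoupling estimate, which removes the information hidden at that scale. For large $\xi\ln d$ the question without the single-scale bound remains open.
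\end{abstract}

\section{Introduction}\label{sec:intro}
We consider a pure state $\psi$ of finitely many spins on $\Z^2$, each of dimension at most $d\geq2$, whose correlations
\[
\Cor(X:Y)=\max_{\|O\|,\|O'\|\leq1}\big|\Tr\big[(O\otimes O')(\rho_{XY}-\rho_X\otimes\rho_Y)\big]\big|
\]
decay in the following sense: there are $\xi>0$, $p\geq0$ and $r_0\geq1$ such that
\begin{equation}\label{eq:clust}
\Cor(X:F_r(X))\leq R^p e^{-r/\xi}
\end{equation}
for all $R\geq2$, all integers $r\geq r_0$ and all boxes $X$ of size at most $R$. Here $\rho_X$ is the reduced state on $X$, and empty sites are treated as spins of dimension one. A \emph{box} is a product of two integer intervals and its \emph{size} is the number of sites on its longest side. The set $X^{+r}$ consists of the sites at $\ell^\infty$ distance at most $r$ from $X$, and $F_r(X)=\Z^2\setminus X^{+r}$. We ask whether \eqref{eq:clust} implies the \emph{area law}
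\begin{equation}\label{eq:area}
S(A)\leq \mathrm{const}\cdot|\partial A|\qquad\text{for all finite }A\subset\Z^2,
\end{equation}
where $S(A)=-\Tr\rho_A\ln\rho_A$, the set $\partial A$ consists of the edges of $\Z^2$ with exactly one endpoint in $A$, and the constant does not depend on the number of spins. Condition \eqref{eq:clust} concerns the state alone: \emph{no Hamiltonian is given}.

One might expect $A$ to be entangled only with a layer of thickness $\xi$ around it. As observed in \cite{VC06}, this reasoning is flawed, since two regions can have a large mutual information and almost no correlations. This phenomenon is known as data hiding \cite{DLT02} and is typical of random states \cite{HLW06}. Brand\~ao and Horodecki \cite{BH15} showed that on a line decay of correlations implies the area law nonetheless, and Cho \cite{Cho18} gave a simpler proof with a better constant. Both arguments compare the decay $e^{-r/\xi}$ with the entropy of a buffer made of $O(r)$ sites. In the plane, a buffer of thickness $r$ around a box of size $R$ has about $Rr$ sites. Hence the comparison fails for large boxes, however small $\xi$ is. The extension to higher dimensions is posed as an open question in \cite{BH15}, under a definition of decay which implies \eqref{eq:clust} with $p=0$.

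Among the area laws based on a Hamiltonian, we find those for gapped chains \cite{AKLV13,Has07}, for locally gapped frustration-free systems in the plane \cite{AAG22} and, very recently, for all unique gapped ground states in the plane \cite{OAI26}. Such states satisfy \eqref{eq:clust} by \cite{HK06}, but the proofs use the Hamiltonian itself. Other criteria valid in higher dimensions require a bound on the number of low-energy states \cite{Mas09}, decay of the mutual information at all scales \cite{WVHC08}, or decay of conditional correlations \cite{AW24}.

A related line of work comes from quantum codes. Bravyi, Poulin and Terhal \cite{BPT10} partition the plane into two families of correctable cells and a sparse set of corners, and conclude that the corners bound the encoded information. Approximate versions are given in \cite{FHKK17} and, for noncommuting gapped Hamiltonians, in \cite{CL26}, where the corners are also restored in stages. The entanglement bootstrap \cite{SKK20} grows large regions by attaching small pieces, at no cost if two entropic axioms hold exactly. We borrow these geometric ideas. Applied at a fixed scale they still leave a contribution from each corner, and therefore an entropy bound proportional to the volume.

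This paper makes two contributions. First, in Section~\ref{sec:walls} we show that data hiding cannot persist across several consecutive walls if the mutual information across each wall is small compared with the logarithm of the inverse correlations. The estimate does not depend on the dimension of the walls. Second, in Section~\ref{sec:growth} we bound the mutual information of a large box by that of smaller ones, with a corner term which is sublinear in the wall thickness. This is small enough for the first estimate to apply, so the two can be iterated. The iteration is carried out in Section~\ref{sec:analysis} and gives a finite-size criterion for the area law (Theorems~\ref{thm:decay} and~\ref{thm:area}). In Section~\ref{sec:appl} we deduce that \eqref{eq:clust} alone implies \eqref{eq:area} when $\xi\ln d\leq\theta_0(p,r_0)$ (Theorem~\ref{thm:short}). To our knowledge this is the first positive answer, in any range of parameters, to the question of \cite{BH15} beyond one dimension. For larger $\xi\ln d$ we do not settle that question, but reduce it to a condition at one scale.

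\section{The dominated walls}\label{sec:walls}
The aim of this section is to turn a bound on the mutual information into decoupling, by means of decay of correlations. We recall a few entropy inequalities, define dominated walls and then study what happens when several walls are placed one after the other.

\subsection{The entropy inequalities}
We set $q=\ln d$ and write $XY$ for the union of disjoint sets. As usual $S(X|Y)=S(XY)-S(Y)$, $I(X:Y)=S(X)-S(X|Y)$ and $I(X:Y|Z)=S(X|Z)-S(X|YZ)$. The mutual information is monotone in each argument and satisfies
\begin{equation}\label{eq:add}
I(X:YZ)\leq I(X:Y)+2q|Z|.
\end{equation}
If two states on $XF$ are at trace distance $t=\frac12\|\rho-\sigma\|_1$, their conditional entropies differ by at most $2tq|X|+(1+t)\ln(1+t)-t\ln t$, see \cite[Lemma 2]{Win16}. Hence, for $X$ nonempty,
\begin{equation}\label{eq:cont}
|S(X|F)_\rho-S(X|F)_\sigma|\leq 5q|X|\,\|\rho-\sigma\|_1^{1/2}.
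\end{equation}
Finally, let $A,Y,F,E$ be a partition of all the sites, $P\subset A$ and $Q\subset E$. Purity gives $S(Y|AF)=-S(Y|E)$, thus by strong subadditivity
\begin{equation}\label{eq:attach}
I(AY:F)-I(A:F)=S(Y|A)+S(Y|E)\leq S(Y|P)+S(Y|Q).
\end{equation}
This is the inequality used in \cite{SKK20} to enlarge a region.

\subsection{The domination property}
\begin{definition}\label{def:dom}
A \emph{wall} is a pair $(A,F)$ of disjoint sets of sites. Let $C$ be the set of the remaining sites, $\Gamma\geq1$ and $\delta>0$. The wall is \emph{$(\Gamma,\delta)$-dominated} if there are a finite-dimensional space $\widetilde\Hs_C\supset\Hs_C$ and a vector $\phi\in\Hs_A\otimes\widetilde\Hs_C\otimes\Hs_F$ such that
\[
\|\phi-\psi\|\leq\delta,\qquad\qquad \Tr_C\phi\phi^*\leq\Gamma\,\rho_A\otimes\rho_F.
\]
\end{definition}
The definition is symmetric in $A$ and $F$. As in \cite{BH15}, we pass from entropies to operator inequalities with the quantum substate theorem \cite{JRS09}. In the form of \cite[Theorem 1]{JN12} it implies the following. If the relative entropy of $\rho$ with respect to $\sigma$ is at most $k$ and $0<\eta<1$, there is a state $\rho'$ with
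\[
\|\sqrt\rho\sqrt{\rho'}\|_1^2\geq1-\eta,\qquad\qquad \rho'\leq(1-\eta)^{-1}e^{(k+\ln2)/\eta}\sigma .
\]
\begin{lemma}\label{lem:sub}
There is a universal constant $c_1\geq4$ such that every wall with $I(A:F)\leq k$ is $(\Gamma_0,\delta_0)$-dominated, where $\delta_0=1/(8e)$ and $9\Gamma_0=e^{c_1(k+1)}$.
\end{lemma}
\begin{proof}
Take $\rho=\rho_{AF}$, $\sigma=\rho_A\otimes\rho_F$ and $\eta=\delta_0^2/2$. By Uhlmann's theorem $\rho'$ has a purification $\phi$ with $\langle\phi,\psi\rangle\geq1-\eta$, that is $\|\phi-\psi\|\leq\delta_0$.
\end{proof}

\subsubsection*{The filter}
Next we realize the domination by a bounded operator acting on one side only, in the spirit of partial smoothing \cite{ABJT20}. Inclusions of spaces are denoted by $1$.
\begin{lemma}\label{lem:filter}
If $(A,F)$ is $(\Gamma,\delta)$-dominated, there is $K:\Hs_A\otimes\Hs_C\to\Hs_A\otimes\widetilde\Hs_C$ with $\|K\|\leq2$, $\|K-1\|\leq2$ and $\|(K-1)\psi\|\leq2\delta$, such that for any system $B$ and any $\chi\in\Hs_A\otimes\Hs_C\otimes\Hs_B$
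\begin{equation}\label{eq:filter}
\Tr_C(K\chi\chi^*K^*)\leq\Gamma\,\rho_A\otimes\Tr_{AC}(\chi\chi^*).
\end{equation}
\end{lemma}
\begin{proof}
Let $\psi=\sum_\alpha\sqrt{p_\alpha}\,e_\alpha\otimes f_\alpha$, with $p_\alpha>0$, be the Schmidt decomposition between $AC$ and $F$. Since $\Tr_{AC}\phi\phi^*\leq\Gamma\rho_F$ we can write $\phi=\sum_\alpha\phi_\alpha\otimes f_\alpha$. Let $\Pi$ be the projector onto the span of the $e_\alpha$, and define $K_0e_\alpha=\phi_\alpha/\sqrt{p_\alpha}$ and $K_0(1-\Pi)=0$, so that $K_0\psi=\phi$. Given $\chi$, we have $\Pi\chi=T\psi$ for some linear map $T:\Hs_F\to\Hs_B$. Then $K_0\chi=T\phi$ and
\[
\Tr_C(K_0\chi\chi^*K_0^*)\leq\Gamma\rho_A\otimes T\rho_FT^*=\Gamma\rho_A\otimes\Tr_{AC}(\Pi\chi\chi^*\Pi)\leq\Gamma\rho_A\otimes\Tr_{AC}(\chi\chi^*).
\]
Let $D=K_0-1$, let $G$ be the spectral projector of $D^*D$ on $[0,1]$ and set $K=K_0G$. Replacing $\chi$ by $G\chi$ gives \eqref{eq:filter}. We have $\|DG\|\leq1$, and both $\|DG\psi\|$ and $\|(1-G)\psi\|$ are at most $\|D\psi\|\leq\delta$. The remaining claims follow from $K=G+DG$ and $K-1=DG-(1-G)$.
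\end{proof}

\subsection{The decoupling of consecutive walls}
We say that $(A_2,F_2)$ \emph{follows $(A_1,F_1)$ with correlation $\varepsilon$} if $F_1^c\subset A_2$ and $\Cor(F_1^c:A_2^c)\leq\varepsilon$. The next two lemmas share the following setting. Both walls are $(\Gamma,\delta)$-dominated and the second follows the first with correlation $\varepsilon$. We write $A'=F_1^c$ and $F'=A_2^c$, which are disjoint. Lemma~\ref{lem:filter} provides a filter $K_1$ on $A'\supset A_1$ and, with the two sides exchanged, a filter $K_2$ on $F'\supset F_2$.

The first lemma says that the two filters fail almost independently, so the error is squared.
\begin{lemma}\label{lem:double}
The wall $(A_1,F_2)$ is $(9\Gamma^2,\,4\delta^2+4\sqrt\varepsilon)$-dominated.
\end{lemma}
\begin{proof}
Let $\phi=K_1\psi+K_2\psi-K_1K_2\psi$, so that $\psi-\phi=(K_1-1)(K_2-1)\psi$. The operators $(K_i-1)^*(K_i-1)$ act on $A'$ and on $F'$, have norm at most $4$ and expectation at most $4\delta^2$. Hence $\|\psi-\phi\|^2\leq16\delta^4+16\varepsilon$.

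By \eqref{eq:filter} the marginals of $K_1\psi$ and $K_2\psi$ on $A_1F_2$ are at most $\Gamma\rho_{A_1}\otimes\rho_{F_2}$. Taking $\chi=K_2\psi$, whose marginal on $F_2$ is at most $\Gamma\rho_{F_2}$, the marginal of $K_1K_2\psi$ is at most $\Gamma^2\rho_{A_1}\otimes\rho_{F_2}$. We conclude with $(\sum_{i=1}^3v_i)(\sum_{i=1}^3v_i)^*\leq3\sum_{i=1}^3v_iv_i^*$.
\end{proof}

The second lemma converts small correlations into a small trace distance. Note that no dimension appears and that $\delta$ is not multiplied by $\Gamma$.
\begin{lemma}\label{lem:trace}
We have $\|\rho_{A_1F_2}-\rho_{A_1}\otimes\rho_{F_2}\|_1\leq60\,\delta+\Gamma^2\sqrt{2\varepsilon}$.
\end{lemma}
\begin{proof}
Let $\sigma=\rho_{A_1}$, $\tau=\rho_{F_2}$ and $\rho=\rho_{A'}$. Let $\Phi_1$ be conjugation by $K_1$ followed by the partial trace down to $A_1$, and define $\Phi_2$ likewise with $K_2$ and $F_2$. By \eqref{eq:filter} the outputs of these maps are supported in the supports of $\sigma$ and $\tau$. All inverses below are taken on supports.

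We use $\|xx^*-yy^*\|_1\leq(\|x\|+\|y\|)\|x-y\|$. From $\|K_1K_2\psi-\psi\|\leq6\delta$ and $\|K_1K_2\psi\|\leq4$ it follows that $(\Phi_1\otimes\Phi_2)(\rho_{A'F'})$ is within $30\delta$ of $\rho_{A_1F_2}$ in trace norm. Similarly, $\Phi_1(\rho)$ and $\Phi_2(\rho_{F'})$ have trace at most $4$ and are within $6\delta$ of $\sigma$ and $\tau$. Thus their product is within $30\delta$ of $\sigma\otimes\tau$. It remains to bound the trace norm of $(\Phi_1\otimes\Phi_2)(\Theta)$, where $\Theta=\rho_{A'F'}-\rho\otimes\rho_{F'}$. By H\"older's inequality it is at most $\|Z\|_2$, with
\[
Z=(\sigma\otimes\tau)^{-1/4}\,(\Phi_1\otimes\Phi_2)(\Theta)\,(\sigma\otimes\tau)^{-1/4}.
\]
For Hermitian $a,b$ on the supports of $\sigma,\tau$ define
\[
u(a)=\Phi_1^*(\sigma^{-1/4}a\sigma^{-1/4}),\qquad\qquad v(b)=\Phi_2^*(\tau^{-1/4}b\tau^{-1/4}),
\]
so that $\Tr[(a\otimes b)Z]=\Tr[(u(a)\otimes v(b))\Theta]$. Let $(a_i)$ be a Hermitian orthonormal basis for the Hilbert--Schmidt product. We claim that
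\begin{equation}\label{eq:uv}
\|v(b)\|\leq\Gamma\|b\|_2,\qquad\qquad\sum_i\|\rho^{1/4}u(a_i)\rho^{1/4}\|_2^2\leq\Gamma^2.
\end{equation}
For $O\geq0$, \eqref{eq:filter} gives $0\leq\Phi_2^*(O)\leq\Gamma\Tr(\tau O)$. The first bound follows by splitting $b$ into its positive and negative parts $b_\pm$, since $\Tr(\tau^{1/2}b_\pm)\leq\|b\|_2$. For the second, write $\rho=\sum_\alpha p_\alpha e_\alpha e_\alpha^*$ and take $\chi=\sum_\alpha\sqrt{p_\alpha}\,e_\alpha\otimes e_\alpha$ in \eqref{eq:filter}. We obtain $\nu=(\Phi_1\otimes\mathrm{id})(\chi\chi^*)\leq\Gamma\sigma\otimes\rho$. Therefore $N=(\sigma\otimes\rho)^{-1/4}\nu(\sigma\otimes\rho)^{-1/4}$ satisfies $0\leq N\leq\Gamma(\sigma\otimes\rho)^{1/2}$ and $\|N\|_2\leq\Gamma$. Moreover
\[
\Tr_{A_1}[(a\otimes1)N]=\rho^{1/4}u(a)^T\rho^{1/4},
\]
with the transpose taken in an eigenbasis of $\rho$. Parseval's identity gives the second bound in \eqref{eq:uv}.

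Now let $\|b\|_2=1$ and $\Theta_b=\Tr_{F'}[(1\otimes v(b))\Theta]$. By the first bound in \eqref{eq:uv} we have $-2\Gamma\rho\leq\Theta_b\leq2\Gamma\rho$, and $\Cor(A':F')\leq\varepsilon$ yields $\|\Theta_b\|_1\leq\Gamma\varepsilon$. Hence
\[
\|\rho^{-1/4}\Theta_b\rho^{-1/4}\|_2^2\leq\|\Theta_b\|_1\,\|\rho^{-1/2}\Theta_b\rho^{-1/2}\|\leq2\Gamma^2\varepsilon,
\]
and by the Cauchy--Schwarz inequality
\[
|\Tr[(a_i\otimes b)Z]|=|\Tr[u(a_i)\Theta_b]|\leq\Gamma\sqrt{2\varepsilon}\,\|\rho^{1/4}u(a_i)\rho^{1/4}\|_2 .
\]
Writing $Z=\sum_ia_i\otimes Z_i$, the maximum of the left-hand side over $b$ is $\|Z_i\|_2$. Summing the squares and using \eqref{eq:uv} we get $\|Z\|_2\leq\Gamma^2\sqrt{2\varepsilon}$.
\end{proof}

\begin{theorem}\label{thm:walls}
Let $m\geq2$ be a power of two and let $(A_i,F_i)$, $i=1,\dots,m$, be walls with $I(A_i:F_i)\leq k$, each following the previous one with correlation $\varepsilon$. Then
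\[
\|\rho_{A_1F_m}-\rho_{A_1}\otimes\rho_{F_m}\|_1\leq8e^{-m/2}+e^{c_1m(k+1)}\sqrt\varepsilon .
\]
\end{theorem}
\begin{proof}
If $\sqrt\varepsilon>e^{-m}/64$ the right-hand side exceeds $2$, so we assume the contrary. Let $\delta_s=e^{-2^s}/8$ and $9\Gamma_s=(9\Gamma_0)^{2^s}$. We claim that $(A_{i+1},F_{i+2^s})$ is $(\Gamma_s,\delta_s)$-dominated whenever $i\geq0$ and $i+2^s\leq m$. For $s=0$ this is Lemma~\ref{lem:sub}. The induction step is Lemma~\ref{lem:double}, because $9\Gamma_s^2=\Gamma_{s+1}$ and $4\delta_s^2+4\sqrt\varepsilon\leq\delta_{s+1}$ for $2^{s+1}\leq m$. The result follows from Lemma~\ref{lem:trace} applied to $(A_1,F_{m/2})$ and $(A_{m/2+1},F_m)$.
\end{proof}

\section{The growth of boxes}\label{sec:growth}
We now study how the quantity
\[
M(R;r)=\max\{I(X:F_r(X)):\ X\text{ is a box of size at most }R\}
\]
grows with $R$. It is nondecreasing in $R$ and nonincreasing in $r$. Only the purity of $\psi$ and the geometry of the plane are used here.

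\subsection{The attachment cost}
\begin{definition}\label{def:cost}
Let $Y$ be a box with one marked side and $w\geq1$ an integer. Let $U$ be the box obtained by moving the marked side outward by $w$, and $V$ the box obtained by moving the other three sides outward by $w$. The \emph{collars} of $Y$ are $P=U\setminus Y$ and $Q=V\setminus Y$, and the \emph{attachment cost} is
\[
\Delta(Y,w)=S(Y|P)+S(Y|Q).
\]
\end{definition}
By \eqref{eq:attach}, $\Delta(Y,w)$ bounds the increase of mutual information when $Y$ is attached along its marked side. The vanishing of such a quantity is an axiom in \cite{SKK20}. Here we bound it in terms of
\[
i(Y,w)=I(U:F_w(U))+I(V:F_w(V)).
\]

\subsubsection*{The corner estimate}
\begin{lemma}\label{lem:crude}
We have $\Delta(Y,w)\leq i(Y,w)+4qw^2$.
\end{lemma}
\begin{proof}
By symmetry we take $Y=[1,a]\times[1,b]$ with the left side marked. Then
\[
U=[1-w,a]\times[1,b],\qquad\qquad V=[1,a+w]\times[1-w,b+w].
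\]
Let $N$ be the set of sites outside $U\cup V$ which are strictly closer to $V$ than to $U$, and let $W$ contain the other sites outside $U\cup V$. The sets $Y,P,Q,N,W$ partition the plane, so $S(Y|PN)=-S(Y|QW)$ and
\begin{equation}\label{eq:five}
\Delta(Y,w)=I(Y:N|P)+I(Y:W|Q)\leq I(U:N)+I(V:W).
\end{equation}
A site of $N\cap U^{+w}$ or of $W\cap V^{+w}$ belongs to $U^{+w}\cap V^{+w}=Y^{+w}$ but not to $U\cup V$. Thus it lies in one of the squares
\[
T_1=[1-w,0]\times[b+1,b+w],\qquad\qquad T_2=[1-w,0]\times[1-w,0].
\]
These contain $2w^2$ sites in total, and we conclude with \eqref{eq:add}.
\end{proof}

\subsubsection*{The refined corner estimate}
The term $qw^2$ is too large for Theorem~\ref{thm:walls}, which requires a mutual information smaller than the wall thickness. However, $N$ touches $U$ only at two points. Therefore most of each corner can itself be attached as a box, with thinner collars.
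\begin{lemma}\label{lem:fine}
Let $1\leq w'<w$ be integers and let the marked side of $Y$ have at least $w'$ sites. Then
\[
\Delta(Y,w)\leq i(Y,w)+\kappa,\qquad\qquad\kappa=8M(3w;w')+24qw'^2.
\]
\end{lemma}
\begin{proof}
We keep the previous notation, so $b\geq w'$. By Lemma~\ref{lem:crude}, every box of size at most $w$ has attachment cost, with collars of width $w'$, at most $\Delta'=2M(3w;w')+4qw'^2$.

The site $(1-s,b+t)\in T_1$ is at distance $t$ from $U$ and $s$ from $V$. Hence it belongs to $N$ if and only if $s<t$, and the same description holds in $T_2$ after a reflection. Let $T_j'$ be the box formed by the sites of $T_j$ at distance greater than $w'$ from $U$. All but at most $2w'^2$ sites of $N$ belong to $F_w(U)\cup T_1'\cup T_2'$. We mark the side of $T_j'$ farthest from $U$ and take collars of width $w'$. The collar on the marked side lies in $F_w(U)$. The other collar lies in $U^{+w}\setminus U$, above $U$ for $j=1$ and below $U$ for $j=2$. We can thus attach $T_1'$ and then $T_2'$ to $F_w(U)$ using \eqref{eq:attach} with $F=U$. Together with \eqref{eq:add} this gives
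\[
I(U:N)\leq I(U:F_w(U))+2\Delta'+4qw'^2 .
\]
For $I(V:W)$ we use the box $T_j''$ formed by the sites of $T_j$ at distance greater than $w'$ from $V$, with its left side marked. Again the collar on the marked side lies in $F_w(V)$, the other lies in $V^{+w}\setminus V$, and at most $2w'^2$ sites of $W$ are left out. The collars of $T_2''$ have second coordinate at most $w'\leq b$, so they do not meet $T_1''$. Therefore
\[
I(V:W)\leq I(V:F_w(V))+2\Delta'+4qw'^2 .
\]
Inserting both bounds in \eqref{eq:five} proves the lemma.
\end{proof}

\subsection{The growth estimate}
\begin{proposition}\label{prop:growth}
For all integers $1\leq w'<w\leq L$ and $n\geq1$,
\[
M(nL;2w)\leq288\,n^2\big(M(5L;w)+M(3w;w')+qw'^2\big).
\]
\end{proposition}
\begin{proof}
Let $\mu=M(5L;w)$. First consider a box $X$ with height in $[w,L+2w]$ and width in $[w,nL+2w]$. Cut it, from left to right, into at most $3n$ slices $Y_1,Y_2,\dots$ of width at most $L$, with $Y_1$ of width at least $w$. We have $I(Y_1:F_w(X))\leq\mu$. For $j\geq2$ mark the left side of $Y_j$. Its collar $P$ lies in the previous slices, while $Q$ lies in $X^{+w}$ and does not meet them. The boxes $U$ and $V$ have size at most $L+4w\leq5L$. Hence \eqref{eq:attach} and Lemma~\ref{lem:fine} give
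\begin{equation}\label{eq:row}
I(X:F_w(X))\leq\mu_1:=3n(2\mu+\kappa).
\end{equation}
Now let both sides of $X$ be in $[w,nL]$. Cut it, from bottom to top, into at most $n$ slices of height at most $L$, the first of height at least $w$, and mark their bottom sides. Estimate \eqref{eq:row} applies to the first slice and to the boxes $U,V$ of the others. The same argument yields
\[
I(X:F_w(X))\leq n(2\mu_1+\kappa)\leq12n^2(\mu+\kappa).
\]
Finally, any box $X$ of size at most $nL$ is contained in a box $X'\subset X^{+w}$ with both sides in $[w,nL]$, and $I(X:F_{2w}(X))\leq I(X':F_w(X'))$.
\end{proof}

\section{Decoupling and entropy analysis}\label{sec:analysis}
In this section we combine Theorem~\ref{thm:walls} with Proposition~\ref{prop:growth}. We assume \eqref{eq:clust} throughout and fix $\theta>0$ such that $\xi q\leq\theta$.

\subsection{Decay of the mutual information}
We begin by specializing Theorem~\ref{thm:walls} to concentric boxes.
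\begin{lemma}\label{lem:reset}
Let $m\geq2$ be a power of two, $w\geq1$ and $g\geq r_0$ integers, and $k\geq1$. Suppose that
\begin{equation}\label{eq:resetcond}
M(2R;w)\leq kq,\qquad 2m(w+g)\leq R,\qquad g\geq(6c_1+4)\,\theta\,\big(mk+p\ln(2R)\big).
\end{equation}
Then $M(R;m(w+g))\leq15qR^2e^{-m/4}$.
\end{lemma}
\begin{proof}
For a box $X$ of size at most $R$, take $A_i=X^{+(i-1)(w+g)}$ and $F_i=F_w(A_i)$, $i=1,\dots,m$. The boxes $A_i$ and $F_i^c$ have size at most $2R$. Hence $I(A_i:F_i)\leq kq$, and by \eqref{eq:clust} each wall follows the previous one with correlation $\varepsilon=(2R)^pe^{-g/\xi}$. Since $q>1/2$ we have $kq+1\leq3kq$ and
\[
\frac g{2\xi}\geq\frac{gq}{2\theta}\geq3c_1mkq+m+\frac p2\ln(2R).
\]
Theorem~\ref{thm:walls} thus gives $\|\rho_{XF_m}-\rho_X\otimes\rho_{F_m}\|_1\leq9e^{-m/2}$. The claim follows from \eqref{eq:cont} and $F_{m(w+g)}(X)\subset F_m$.
\end{proof}

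\begin{theorem}\label{thm:decay}
There is an integer $\ell_*=\ell_*(\theta,p,r_0)\geq r_0$ with the following property. If
\begin{equation}\label{eq:seed}
M(\ell^{30};\ell)\leq\ell^2\ln d
\end{equation}
for one integer $\ell\geq\ell_*$, then
\begin{equation}\label{eq:decay}
M\big(R;\lceil R^{1/3}\rceil\big)\leq e^{-R^{1/300}}\ln d\qquad\text{for all }R\geq\ell^9 .
\end{equation}
\end{theorem}
\begin{proof}
Each numerical inequality below holds once $\ell_*$ is large enough in terms of $\theta,p,r_0$.

Let first $\ell^9\leq R\leq\ell^{29}$. We use Lemma~\ref{lem:reset} with $w=\ell$, $k=\ell^2$, $g=\lceil\ell^{5/2}\rceil$ and $\ell^{1/4}\leq m<2\ell^{1/4}$. Conditions \eqref{eq:resetcond} hold by \eqref{eq:seed}, since $mk\leq2\ell^{9/4}$ and $m(w+g)\leq\ell^3\leq R^{1/3}$. We obtain the bound $15qR^2\exp(-\ell^{1/4}/4)$, which implies \eqref{eq:decay} as $R^{1/300}\leq\ell^{1/10}$.

Let now $R>\ell^{29}$ and suppose that \eqref{eq:decay} holds on $[\ell^9,R/2]$. Set
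\[
L=\lceil R^{0.97}\rceil,\qquad n=\lceil2R/L\rceil,\qquad w=\lceil(5L)^{1/3}\rceil,\qquad w'=\lceil(3w)^{1/3}\rceil .
\]
Then $n\leq R^{0.031}$, $R^{0.323}\leq w\leq R^{0.324}$ and $w'\leq R^{0.108}$. Both $5L$ and $3w$ lie in $[\ell^9,R/2]$, because $29\cdot0.323>9$. Hence $M(5L;w)\leq q$ and $M(3w;w')\leq q$, and Proposition~\ref{prop:growth} gives
\[
M(2R;2w)\leq288\,R^{0.062}(2+R^{0.216})\,q\leq R^{0.28}q .
\]
We apply Lemma~\ref{lem:reset} with walls of thickness $2w$, $g=w$, $k=R^{0.28}$ and $R^{0.005}\leq m<2R^{0.005}$. Conditions \eqref{eq:resetcond} hold since $mk\leq2R^{0.285}$, $g\geq R^{0.323}$ and the total thickness is $3mw\leq6R^{0.329}\leq R^{1/3}$. Therefore
\[
M(R;\lceil R^{1/3}\rceil)\leq15qR^2\exp(-R^{0.005}/4)\leq qe^{-R^{1/300}}.
\]
Induction over dyadic ranges of $R$ completes the proof.
\end{proof}
The step above shows why Lemma~\ref{lem:fine} is needed. Its corner term is of order $w^{2/3}$, which leaves room for the factor $n^2$ and for the $m$ walls, whereas Lemma~\ref{lem:crude} would give $w^2$.

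\subsection{The area law}
We derive the entropy bound from \eqref{eq:decay} with the three-set argument of \cite{BPT10}, applied to cells whose size grows with their distance from the boundary.
\begin{theorem}\label{thm:area}
Under the assumptions of Theorem~\ref{thm:decay}, every finite $A\subset\Z^2$ satisfies
\[
S(A)\leq c\,\ell^9\,|\partial A|\ln d,
\]
where $c$ is a universal constant.
\end{theorem}
\begin{proof}
By subadditivity we may assume that $A$ is connected. Let $B_j$ be the finite connected components of $A^c$ and $\widehat A=A\cup\bigcup_jB_j$. Then $S(A)\leq S(\widehat A)+\sum_jS(B_j)$ by the Araki--Lieb inequality, and $|\partial A|=|\partial\widehat A|+\sum_j|\partial B_j|$. Each of these sets is connected and has a connected complement, so we may assume the same of $A$. By planar duality its boundary is then a single closed curve of length $\lambda=|\partial A|$.

Let $s_0$ be the power of two in $[\ell^9,2\ell^9)$. Call \emph{cells} the maximal dyadic squares $D$ of side $s\geq s_0$ such that $D^{+s}\subset A$. They are pairwise disjoint. By maximality, a cell of side $s$ lies within distance $O(s)$ of the boundary, and $s\leq\lambda$. Cutting the boundary into $\lceil\lambda/s\rceil$ arcs of length at most $s$ shows that there are $O(\lambda/s)$ cells of side $s$. The sites of $A$ outside all cells lie within distance $O(s_0)$ of the boundary. Their number is $O(s_0\lambda)$, which for $\lambda<s_0$ follows from $|A|\leq\lambda^2$.

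Identify a cell $D$ with $[1,s]^2$, let $w=\lceil s^{1/3}\rceil\leq s/8$ and define the boxes
\[
X_D=[1,s-w]^2,\qquad Y_D=[2w+1,s-2w]\times[s-w+1,s],\qquad Y_D'=[s-w+1,s]\times[2w+1,s-2w].
\]
They cover all but $7w^2$ sites of $D$. Let $X$ be the union of the $X_D$, let $Y$ be the union of the $Y_D$ and $Y_D'$, and let $Z=A\setminus(X\cup Y)$. Summing over the powers of two $s\geq s_0$,
\begin{equation}\label{eq:Z}
|Z|+\#\{\text{cells}\}=O\Big(s_0\lambda+\sum_s\frac\lambda s\,s^{2/3}\Big)=O(s_0\lambda).
\end{equation}

Two distinct cells are separated by a horizontal or a vertical line, say vertical. Let $w$ be the parameter of the smaller one. The set $X$ avoids the last $w$ columns of the left cell and $Y$ avoids the first $w$ columns of the right cell. Thus two boxes of $X$, or two boxes of $Y$, taken from these two cells are at distance greater than $w$. Within a cell we also have $\dist(Y_D,Y_D')>w$ and $\dist(D,A^c)>w$.

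Order the boxes of $X$ by nonincreasing side of their cell. For each box $B$, the set $A^c$ and all the earlier boxes are contained in $F_w(B)$, where $w$ is the parameter of the cell of $B$. By the chain rule and \eqref{eq:decay},
\[
I(X:A^c)\leq\sum_BI(B:F_w(B))\leq q\,\#\{\text{cells}\}.
\]
In the same way $I(Y:A^c)\leq2q\,\#\{\text{cells}\}$. Finally, purity and \eqref{eq:add} give
\[
2S(A)=I(X:A^c)+I(YZ:A^c)\leq3q\,\#\{\text{cells}\}+2q|Z|,
\]
and the result follows from \eqref{eq:Z}.
\end{proof}

\section{Applications}\label{sec:appl}
We verify the criterion \eqref{eq:seed} in two situations. In the first it follows from \eqref{eq:clust} alone, while in the second the correlation length is arbitrary.

\subsection{States with a short correlation length}
\begin{theorem}\label{thm:short}
For all $p\geq0$ and $r_0\geq1$ there are $\theta_0>0$ and $c_0<\infty$, depending only on $p$ and $r_0$, such that every pure state satisfying \eqref{eq:clust} with $\xi\ln d\leq\theta_0$ obeys
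\[
S(A)\leq c_0\,|\partial A|\ln d\qquad\text{for all finite }A\subset\Z^2 .
\]
\end{theorem}
\begin{proof}
Let $\ell=\ell_*(1,p,r_0)$ and $R=\ell^{30}$. Let $X$ be a box of size at most $R$, $F=F_\ell(X)$ and $\Theta=\rho_{XF}-\rho_X\otimes\rho_F$. Set $h=\dim\Hs_X\leq e^{qR^2}$. Expanding in the $h^2$ Weyl unitaries $O_j$ on $X$, we have
\[
\Theta=h^{-1}\sum_jO_j^*\otimes\Tr_X[(O_j\otimes1)\Theta],
\]
and therefore $\|\Theta\|_1\leq h^2\Cor(X:F)$. If $\xi q\leq\theta_0$ this is at most $R^p\exp(-q(\ell/\theta_0-2R^2))$. Since $q\geq\ln2$, we can choose $\theta_0\leq1$, depending only on $p$ and $\ell$, so that $\|\Theta\|_1\leq(5R^2)^{-2}$. Then \eqref{eq:cont} yields $M(R;\ell)\leq q$, and Theorem~\ref{thm:area} applies with $\theta=1$.
\end{proof}
The factor $h^2$ grows exponentially with the volume of $X$, so this direct comparison works only for boxes of bounded size. All the larger scales are reached through Theorem~\ref{thm:decay}.

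\subsection{States locally close to a decoupled state}
\begin{theorem}\label{thm:local}
Let $\psi$ satisfy \eqref{eq:clust} and let $\ell\geq\ell_*(\xi\ln d,p,r_0)$ be an integer. Suppose that for each box $X$ of size at most $\ell^{30}$ there is a pure state $\phi$, possibly depending on $X$, such that
\[
I(X:F_\ell(X))_\phi=0,\qquad\qquad\|\rho_{X^{+\ell}}-\phi_{X^{+\ell}}\|_1\leq(135\,\ell^{58})^{-2},
\]
where $\phi_B$ is the marginal of $\phi$ on $B$. Then $S(A)\leq c\,\ell^9|\partial A|\ln d$ for all finite $A$. The same conclusion holds if instead every single site has entropy at most $\frac12\ell^{-58}\ln d$.
\end{theorem}
\begin{proof}
For a pure state $I(X:F_\ell(X))=S(X)+S(X^{+\ell})-S(X^{+\ell}\setminus X)$. Each of the three sets has at most $9\ell^{60}$ sites. By \eqref{eq:cont} each entropy differs from its value in $\phi$ by at most $q\ell^2/3$, which proves \eqref{eq:seed}. In the second case $I(X:F_\ell(X))\leq2S(X)\leq\ell^2q$ by subadditivity.
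\end{proof}
For instance, $\phi$ can be a product state, the output of a local circuit of depth small compared with $\ell$, or a toric code state. The required accuracy does not depend on the number of spins.

Decay of correlations cannot be removed from this statement. Indeed, tile a large square with surface code patches whose distance is much larger than $\ell^{30}$, and pair the logical qubits of the left and right halves in Bell states. Then $M(\ell^{30};\ell)=0$, while the entropy of one half grows like its volume.

\section{Conclusion}
We have shown that a pure state on the square lattice with exponentially decaying correlations obeys the area law as soon as its mutual information satisfies the bound \eqref{eq:seed} at one sufficiently large scale. The bound then improves by itself and becomes stretched exponentially small at all larger scales, see Theorems~\ref{thm:decay} and~\ref{thm:area}. The criterion holds automatically when $\xi\ln d$ is below a threshold, which answers the question of \cite{BH15} in two dimensions in that regime. It also holds, for any correlation length, for states which are locally close to a decoupled state.

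The threshold obtained here is very small and we have not optimized it. Above it, we do not know whether decay of correlations alone implies the area law. Our results show that a family of counterexamples with fixed $\xi,p,r_0,d$ must violate \eqref{eq:seed} for every $\ell\geq\ell_*$, hence it must hide information at all scales. Finally, Theorem~\ref{thm:walls} is independent of the geometry, but Proposition~\ref{prop:growth} is planar. In three dimensions the corners become edges as long as the boxes, and the iteration of Section~\ref{sec:analysis} does not close.

\end{document}
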